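# Noisy Subspace Clustering in Polynomial Time near the Statistical Limit

Claude

*Autonomous unpublished manuscript*

## Abstract

We study subspace clustering in the noisy union of subspaces model, where points are drawn from $K$ arbitrary subspaces of $\mathbb R^n$ and perturbed by Gaussian noise of variance $\sigma^2$ per coordinate. Let $\Delta$ be the smallest Frobenius distance between the projectors onto two of the subspaces. For balanced clusters and every fixed $\eta>0$, we give an algorithm that uses $\mathrm{poly}(n,K)$ samples and operations and finds the correct clustering whenever $\Delta^2\gtrsim(1+\sigma^2)^2\log^{1+\eta}(nK)$. The subspaces may intersect, be nested, and have normalized affinity tending to one. For every arrangement and every noise level bounded away from zero, this condition is necessary up to the factor $\log^\eta(nK)$, even if the subspaces are known. The factor can be removed in time $(nK)^{O(\log\log(nK))}$. The algorithm is a new initialization method followed by one assignment step of the K-subspaces method.

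## 1. Introduction

Subspace clustering (SC) asks for a partition of unlabeled points that lie near a union of subspaces (UoS). Most of its theory concerns the semi-random model, in which the subspaces are arbitrary and the points on them are random. Guarantees in this model depend on the noise level and on the largest normalized affinity $\kappa\in[0,1]$ between two subspaces. For subspaces of a common dimension $d$, we have $\Delta^2=2d(1-\kappa^2)$.

Wang et al. (2022) analyzed the K-subspaces (KSS) method for noiseless data with $\kappa\le1/2$ and left the noisy model open. Much harder instances can be classified when the subspaces are known. At constant noise, $N$ points can then be labeled correctly as soon as $1-\kappa^2\gtrsim(\log N)/d$. This raises a basic question: can an efficient algorithm that does not know the subspaces do nearly as well, for any number of subspaces in any position? We show that it can, given polynomially many samples.

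### 1.1 Related Works

Noisy guarantees are known for sparse subspace clustering (Soltanolkotabi et al., 2014; Wang & Xu, 2016) and for thresholding (Heckel & Bölcskei, 2015). These methods need far fewer samples than ours, but the guarantees require $\kappa$ to decay with $\log N$. Liu et al. (2026) bound the clustering error of global minimizers of the KSS objective under noise, without an algorithm for finding them. Table 1 compares the conditions.

**Table 1.** Requirements for balanced clusters of dimension $d$, where $\nu=1+\sigma^2$.

| References | Noise | Requirement | Time |
|---|---|---|---|
| Soltanolkotabi et al.; Wang & Xu; Heckel & Bölcskei | yes | $\kappa\to0$ as $N$ grows, and a noise bound | polynomial |
| Wang et al. (2022) | no | $\kappa\le1/2$, and conditions for initialization | polynomial |
| Liu et al. (2026) | yes | $1-\kappa^2\gtrsim\sigma K\sqrt{n/d}$ | global minimizer |
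| **This work** | yes | $1-\kappa^2\gtrsim\nu^2\log^{1+\eta}(nK)/d$ | $(nK)^{O(1/\eta)}$ |
| **This work** | yes | $1-\kappa^2\gtrsim\nu^2\log(nK)/d$ | $(nK)^{O(\log\log(nK))}$ |

Our model is also a mixture of centered Gaussians. Diakonikolas et al. (2023a) list-decode covariances in polynomial time, with relative Frobenius error polynomial in $K$. Anderson et al. (2024) cluster general well-separated centered mixtures in time $\mathrm{poly}(n)f(K)$, where $f$ is an iterated exponential. They also describe the main obstacle to moment methods. The data reveal only *symmetrized* powers of the covariances, whose flattenings have high rank and can cancel. Ge et al. (2015) and Bafna et al. (2022) undo this symmetrization for smoothed or generic instances. We make no genericity assumption.

The closest technique is that of Liu & Li (2022), who cluster identity-covariance Gaussians in polynomial time at mean separation $\log^{1/2+\eta}K$. Diakonikolas & Kane (2024) extended it, and Cao et al. (2026) used that extension to learn mixtures of linear regressions. From Liu & Li we take two ideas: compressing high-order moments one degree at a time, and testing whether two samples share a component. These works rely on moment matrices of rank at most $K$, which are unavailable here. Some further structure is needed, since polylogarithmically separated mixtures with an unknown bounded covariance are hard for statistical query algorithms (Diakonikolas et al., 2023b). We also use the classical device of splitting a Gaussian sample by adding correlated noise (see Leiner et al., 2021).

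### 1.2 Our Contributions

To our knowledge, ours is the first algorithm for noisy SC that is polynomial in both $n$ and $K$ and works at polylogarithmic separation for every arrangement. Its separation requirement is almost optimal.

The main new ingredient replaces the rank bound used in earlier work. From the data we estimate two positive semidefinite moment matrices. One is generated by vectors *in* the subspaces and the other by vectors *normal* to them. Both have high rank, and both dominate the signal that we want to keep. Vectors of the two kinds are nearly orthogonal when the subspaces are close, so the product of the two matrices has small trace. This trace does not increase under spectral truncation by either matrix, and it bounds the dimension that survives both truncations.

*Notation.* We write $\|\cdot\|$ for the spectral norm of a matrix or the Euclidean norm of a vector or tensor, and $\|\cdot\|_F$ for the Frobenius norm. Let $\mathcal K$ be the set of symmetric $n\times n$ matrices with $0\preceq M\preceq I$. The orthogonal projector onto a subspace $V$ is $\Pi_V$, and $T[H]=H^\top TH$. For symmetric $B$ and $x\in\mathbb C^n$, let $q_B(x)=x^\top Bx$, without conjugation. Let $u\in\mathbb C^n$ be a standard circular Gaussian, so that $\mathbb Euu^*=I$ and $\mathbb Euu^\top=0$. The Fischer inner product of real polynomials is $\langle f,g\rangle_{\mathcal F}=\mathbb Ef(u)\overline{g(u)}$. The symbols $C,c$ denote positive absolute constants that may change from line to line. We count real arithmetic operations, Gaussian draws, and exact eigendecompositions at polynomial cost.

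## 2. Preliminaries and Main Results

### 2.1 Noisy UoS Model

**Definition 1.** Let $S_1,\dots,S_K\subseteq\mathbb R^n$, $K\ge2$, be subspaces with orthonormal bases $U_k$ and projectors $P_k=U_kU_k^\top$. Samples are independent. Each has a hidden label $k$, drawn with probability $w_k\ge w$, and equals
$$z=U_ka+\sigma e,$$
where $a$ and $e$ are independent standard Gaussian vectors. Thus $z\sim\mathcal N(0,P_k+\sigma^2I)$ given $k$.

The algorithm knows $\sigma\ge0$ and $w$. It does not know $K$, the weights, or the dimensions. For a failure probability $\delta\in(0,1/2]$, put
$$\Delta=\min_{k\ne l}\|P_k-P_l\|_F,\qquad \nu=1+\sigma^2,\qquad L=\log\frac n{w\delta}.$$

### 2.2 The KSS Assignment Step

For a finite list $\mathcal L\subset\mathcal K$, define
$$J_\tau(z)=\operatorname*{arg\,min}_{M\in\mathcal L}\|zz^\top-\tau I-M\|_F,\qquad J=J_{\sigma^2},$$
with ties broken by position in the list. If $\mathcal L$ consists of projectors, then $J(z)$ maximizes $\|Mz\|^2-(\sigma^2+\tfrac12)\operatorname{rank}M$. This is the KSS assignment step with a correction for unequal dimensions.

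### 2.3 Initialization Method

Call $\mathcal L\subset\mathcal K$ a *$\rho$-cover* if every $P_k$ is within Frobenius distance $\rho$ of a member of $\mathcal L$, and every member is within $\rho$ of some $P_k$. The list $\{0\}$ is a $\sqrt n$-cover. Each round of our method halves the radius, using a *pair test* that decides whether two samples come from nearby subspaces. Every step draws fresh samples.

**Algorithm 1.** Input: $\sigma,w,\delta$ and a separation parameter $\Lambda$.

1. Set $\mathcal L=\{0\}$, $\rho=\sqrt n$ and $\rho_*=\nu\sqrt{\Lambda L}/10$.
2. While $\rho>\rho_*$:
   - *Pair tests.* For each $M\in\mathcal L$, build the test of Proposition 3.
   - *Subspace update.* Draw $\lceil3L/w\rceil$ samples, called seeds. For each seed $x^\circ$, set $M=J(x^\circ)$ and draw $e^{CL}$ more samples. Keep those $x$ for which $\|J(x)-M\|_F\le4\rho$ and the test of $M$ accepts $(x^\circ,x)$. Project the average of $xx^\top-\sigma^2I$ over the kept samples onto $\mathcal K$.
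   - Replace $\mathcal L$ by the list of these projections, and $\rho$ by $\rho/2$.
3. Take a maximal sublist with pairwise distances greater than $2\rho$. Return the nearest orthogonal projector to each of its members.

### 2.4 Main Theorems

**Theorem 1.** *There is an absolute constant $C_0$ such that the following holds. Suppose that $\Lambda\ge C_0$ and*
$$\Delta^2\ge\Lambda\,\nu^2L .$$
*Then Algorithm 1 can be run with at most*
$$N_0=\Big(\frac n{w\delta}\Big)^{O(1+\log L/\log\Lambda)}$$
*samples and operations, and has the following guarantees.*

*(i) With probability at least $1-\delta$, it returns exactly $K$ projectors, and after relabeling $\|\hat P_k-P_k\|_F\le\Delta/5$ for all $k$.*

*(ii) On this event, the assignment step mislabels a new sample with probability at most $\exp(-c\Delta^2/\nu^2)$.*

*(iii) Given $N\ge2N_0$ samples, run the algorithm on each half and use its output to label the other half. This clusters all $N$ samples correctly with probability at least $1-2\delta-N\exp(-c\Delta^2/\nu^2)$.*

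Taking $\Lambda=C_0L^\eta$ gives polynomial time.

**Corollary 1.** *Let $\eta\in(0,1]$ and $N\ge(n/(w\delta))^{C/\eta}$. If $\Delta^2\ge C\nu^2\max\{L^{1+\eta},\log N\}$, then all $N$ samples can be clustered correctly in time $\mathrm{poly}(N)$ with probability at least $1-3\delta$.*

A standard testing argument gives a converse for every arrangement.

**Theorem 2.** *Let $\sigma>0$. Any procedure, even one that knows the subspaces and weights, finds the correct partition of $N$ samples with probability at most*
$$K!\,\exp\Big(-\tfrac12Nw\,e^{-\Delta^2/(2\sigma^2\nu)}\Big).$$
*This tends to zero as $N\to\infty$ if $N\ge w^{-8}$ and $\Delta^2\le\sigma^2\nu\log N$.*

We make three remarks. First, when $\sigma$ is bounded away from zero, $\sigma^2\nu$ is of order $\nu^2$. Corollary 1 then matches Theorem 2 up to a factor $O(L^\eta)$. Second, $\Lambda=C_0$ gives parts (i) and (ii) at separation $\Delta^2\asymp\nu^2L$, with exponent $O(1+\log L)$. Third, at any fixed affinity below one, Corollary 1 tolerates $\sigma$ as large as $d^{1/4}$, up to logarithmic factors.

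The result also covers uniformly distributed points, as in the semi-random model of Wang et al. (2022), and some anisotropic data.

**Corollary 2.** *Theorem 1(iii) holds, with different constants, in each of the following models.*

*(a) All subspaces have dimension $d$, and $a$ is uniform on the sphere of radius $\sqrt d$.*

*(b) The $P_k$ are arbitrary matrices in $\mathcal K$ with $\operatorname{tr}(P_k-P_k^2)\le\Lambda\nu^2L^2$, and $z\sim\mathcal N(0,P_k+\sigma^2I)$ given $k$.*

## 3. Proofs of Main Results

This section states the steps of the argument. Their proofs are in the appendix.

By decreasing $\delta$ and $\Lambda$ by constant factors, we may assume that $L$ exceeds any given absolute constant. Put
$$t=2\lceil C_1L/\log\Lambda\rceil,\qquad Z=e^LL^t.$$
We choose $C_1$ large and then $C_0$ large. In every round $\rho\ge\rho_*$, so for any prescribed absolute constants $c,C$,
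$$t\le L,\qquad \rho\ge C\nu\sqrt L,\qquad \Big(\frac{c\rho}{\nu\sqrt t}\Big)^t\ge\Lambda^{t/4}\ge e^{CL}.\tag{1}$$
The constants in the lemmas below do not depend on $C_0$ or $C_1$. Note that $n,K,1/w\le e^L\le Z$. The total cost will be $Z^C$, which is the stated bound on $N_0$. The algorithm aborts if it exceeds this budget.

Fix a round, and assume that $\mathcal L$ is a $\rho$-cover. By construction, $|\mathcal L|\le e^{2L}$.

### 3.1 Analysis of Cluster Assignment Step

**Lemma 1.** *Let $\mathcal L$ be any $\rho$-cover and $y\sim\mathcal N(0,P_k+\tau I)$ with $0\le\tau\le5\nu$. For $r\ge2\rho$,*
$$\mathbb P\big(\|J_\tau(y)-P_k\|_F\ge r\big)\le2|\mathcal L|\exp(-cr^2/\nu^2).$$

We use the assignment step to localize the problem. Fix $M\in\mathcal L$, let $r_k=\|P_k-M\|_F$, and call $k$ *near* if $r_k\le6\rho$. Define the even function
$$\phi_\tau(y)=\mathbf 1\{\|J_\tau(y)-M\|_F\le8\rho\},$$
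and let $p_k$ be its mean under $\mathcal N(0,P_k+\tau I)$. If $r_k\ge16\rho$, then $\phi_\tau(y)=1$ forces $\|J_\tau(y)-P_k\|_F\ge r_k/2$. Lemma 1 and (1) therefore give
$$p_k\ge1-e^{-100L}\ \text{ if $k$ is near},\qquad p_k\le e^{-Lr_k^2/\rho^2}\ \text{ if } r_k\ge16\rho.\tag{2}$$
Consequently,
$$p_k(1+r_k/\rho)^{8t}\le C^t\quad\text{for all }k.\tag{3}$$

### 3.2 Analysis of Pair Test

Keep $M$ fixed. A *target* is a matrix $B=(P_k-P_l)/\rho$ with $k,l$ near, so $\|B\|_F\le12$. We want a space of polynomials of dimension $Z^C$ that nearly contains $q_B^t$ for every target.

Let $\mathcal E=\mathbb R^{n\times n}$. A tensor $H\in\mathcal E^{\otimes j}$ defines the polynomial $f_H(x)=\langle H,(xx^\top)^{\otimes j}\rangle$, where the pairing is bilinear. We have
$$f_{H\otimes B}=f_H\,q_B,\qquad \|f_H\|_{\mathcal F}^2\le(2j)!\,\|H\|^2 .$$
The next lemma supplies the two moment matrices described in Section 1.2.

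**Lemma 2.** *There are positive semidefinite matrices $T_j^+,T_j^-$ on $\mathcal E^{\otimes j}$, $0\le j\le t$, with the following properties for both signs and every target $B$.*

*(i) For unit tensors $H,H'$, the number $H^\top T_j^\pm H'$ is the mean of a statistic with second moment at most $L^{Ct}$. The statistic uses two samples and one evaluation each of $f_H$ and $f_{H'}$. In particular, $\|T_j^\pm\|\le L^{Ct}$.*

*(ii) $\langle f_H,q_B^j\rangle_{\mathcal F}^2\le Z^C\,T_j^\pm[H]$.*

*(iii) $T_j^\pm[H\otimes B]\le L^C\,T_{j-1}^\pm[H]+e^{-cL^3}\|H\|^2$.*

*(iv) For a subspace $V\subseteq\mathcal E^{\otimes j}$, let $\Phi(V)=\operatorname{tr}(\Pi_VT_j^+\Pi_VT_j^-)$. Then $\Phi(\mathbb R)\le1$ at $j=0$, and $\Phi(V\otimes\mathcal E)\le L^C\Phi(V)+1$ for $j<t$.*

Below we estimate matrices of size at most $Z^C$ to accuracy $Z^{-C}$, from statistics with second moment at most $Z^C$. By Chebyshev's inequality, each estimate costs $Z^C$ and fails with probability at most $e^{-20L}$. There are $O(t|\mathcal L|)$ estimates in a round, and we assume from now on that all succeed.

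**Proposition 1.** *Let $Z^{-C}\le\varepsilon\le1$. At cost $(Z/\varepsilon)^C$, one can compute subspaces $V_0=\mathbb R$ and $V_j\subseteq V_{j-1}\otimes\mathcal E$, $j\le t$, and orthogonal decompositions*
$$V_{j-1}\otimes\mathcal E=V_j\oplus W_j^+\oplus W_j^-$$
*such that $\dim V_j\le L^{Ct}/\varepsilon^2$ and $T_j^\pm[H]\le2\varepsilon\|H\|^2$ for $H\in W_j^\pm$.*

By Lemma 2(ii), the discarded directions are nearly orthogonal to $q_B^j$. This does not yet place $q_B^j$ close to $\{f_H:H\in V_j\}$, because the tensor and Fischer norms differ. The next step corrects this without increasing the dimension.

**Proposition 2.** *At cost $Z^C$, one can compute a subspace $\mathcal U\subseteq\mathcal E^{\otimes t}$ of dimension at most $Z^C$ and an inner product on it of the form*
$$\langle H,H'\rangle_*=\langle f_H,f_{H'}\rangle_{\mathcal F}+H^\top\tilde RH',\qquad \tilde R\succeq\tfrac\gamma2I,\qquad\gamma\ge Z^{-C}.$$
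*For every target $B$, some $H\in\mathcal U$ satisfies $\|f_H-q_B^t\|_{\mathcal F}^2+\tilde R[H]\le Z^{-10}$. The polynomials $f_H$, $H\in\mathcal U$, can be evaluated at cost $Z^C$.*

A test that used all of $\mathcal U$ would lose a power of $L$ in the separation. We instead select a single polynomial, using the linear functional
$$m(f)=\rho^{-t}\,\mathbb E\big[\phi_{\sigma^2}(x)f(x+\mathrm iy)\big],$$
where $x$ is a sample and $y\sim\mathcal N(0,M+\sigma^2I)$ is independent of it.

**Lemma 3.** *For homogeneous $f$ of degree $2t$, we have $|m(f)|\le\Gamma\|f\|_{\mathcal F}$, where $\Gamma=(C/\sqrt t)^t$. The statistic defining $m(f)$ has second moment at most $\Gamma^2\|f\|_{\mathcal F}^2$. Every target with $\|B\|_F\ge1/8$ satisfies $m(q_B^t)\ge wc^t$.*

**Proposition 3.** *At cost $Z^C$, one can build a randomized test, computable at cost $Z^C$, with the following property. Let $x^\circ,x$ be independent samples with near labels $k,l$. If $k=l$, the test accepts with probability at least $1-2e^{-20L}$. If $\|P_k-P_l\|_F\ge\rho/8$, it rejects with at least that probability.*

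### 3.3 Analysis of Subspace Update Step

**Proposition 4.** *With probability at least $1-2e^{-2L}$, one round of Algorithm 1 turns a $\rho$-cover into a $(\rho/2)$-cover.*

Theorem 1 follows by iterating Proposition 4 and applying Lemma 1 once more; see Appendix E.

## 4. Concluding Remarks

With polynomially many samples, noisy SC can be solved efficiently almost down to the separation needed to classify with known subspaces. The polynomial has a large degree, and we make no claim of practical efficiency. Two questions remain open. The first is whether polynomial time is possible at $\Delta^2\asymp\nu^2L$; our loss comes from the factors $L^C$ paid at each degree. The second concerns $\sigma\to0$, where Theorem 1 still applies but no longer matches Theorem 2.

# Appendix

## A. Gaussian Inequalities

We use three standard facts (Janson, 1997; Vershynin, 2018).

*Hanson–Wright inequality.* If $y\sim\mathcal N(0,\Sigma)$, $D$ is symmetric and $s>0$, then with probability at least $1-2e^{-s}$,
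$$|\langle yy^\top-\Sigma,D\rangle|\le C\|\Sigma\|\big(\sqrt s\,\|D\|_F+s\|D\|\big).\tag{4}$$

*Hypercontractivity.* A real or complex polynomial $f$ of degree at most $2j$ in Gaussian variables satisfies $\|f\|_{L^p}\le(p-1)^j\|f\|_{L^2}$ for $p\ge2$.

*Concentration.* If a set has standard Gaussian measure at least $e^{-5L}$, its $C\sqrt L$-neighborhood has measure at least $1-e^{-20L}$.

**Lemma 4.** *Let $D$ be real symmetric and $j\ge1$.*

*(a) If $f$ is homogeneous of even degree at most $2j-2$, then*
$$\|q_Df\|_{\mathcal F}^2\le j\big(2\|D\|_F^2+8j\|D\|^2\big)\|f\|_{\mathcal F}^2 .$$

*(b) Let $\zeta$ be a centered complex Gaussian vector with $\mathbb E\zeta\zeta^\top=D$, $\|D\|\le1$ and $\mathbb E\zeta\zeta^*\preceq12\nu I$. If $f$ is homogeneous of degree $2j$, then*
$$\mathbb Ef(\zeta)=\frac{\langle f,q_D^j\rangle_{\mathcal F}}{2^jj!},\qquad \|f(\zeta)\|_{L^8}\le C^j\Big(\nu+\frac{\|D\|_F}{\sqrt j}\Big)^j\|f\|_{\mathcal F}.$$

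*Proof.* In the Fischer inner product, $\partial_i$ is adjoint to multiplication by $x_i$. Hence $\partial_D=\sum_{a,b}D_{ab}\partial_a\partial_b$ is adjoint to multiplication by $q_D$. Moreover,
$$\partial_Dq_D-q_D\partial_D=4x^\top D^2\nabla+2\|D\|_F^2 .$$
On degree $s$, the right side is at most $4s\|D\|^2+2\|D\|_F^2$. So the squared norm $b_s$ of multiplication by $q_D$ on degree $s$ satisfies $b_s\le b_{s-2}+4s\|D\|^2+2\|D\|_F^2$, with $b_{-2}=0$. Summing gives (a).

For (b), Wick's formula gives
$$f(\zeta)=\sum_{i=0}^j\frac{:\!(\partial_D^if)(\zeta)\!:}{2^ii!},$$
where the colons denote the Wick product. The term $i=j$ is the mean, and $\partial_D^jf=\langle f,q_D^j\rangle_{\mathcal F}$. For homogeneous $g$ of degree $s$ with symmetric coefficient tensor $G$,
$$\mathbb E|\!:\!g(\zeta)\!:\!|^2=s!\,\langle G,(\mathbb E\zeta\zeta^*)^{\otimes s}G\rangle\le(12\nu)^s\|g\|_{\mathcal F}^2 .$$
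By (a), $\|\partial_D^if\|_{\mathcal F}\le b^i\|f\|_{\mathcal F}$ with $b^2=j(2\|D\|_F^2+8j)$. Since $1/i!\le e^j/j^i$, we obtain $\|f(\zeta)\|_{L^2}\le e^j(12\nu+b/(2j))^j\|f\|_{\mathcal F}$. Hypercontractivity finishes the proof. ∎

## B. Proofs in Section 3.1

*Proof of Lemma 1.* Let $\Xi=yy^\top-\tau I-P_k$, and choose $M'\in\mathcal L$ within $\rho$ of $P_k$. Suppose $M\in\mathcal L$ has $s=\|M-P_k\|_F\ge r$. The event $J_\tau(y)=M$ implies
$$2\langle\Xi,M-M'\rangle\ge s^2-\rho^2\ge3s^2/4 .$$
Here $\|M-M'\|_F\le3s/2$ and $\|M-M'\|\le1$. By (4), this event has probability at most $2e^{-cs^2/\nu^2}$. Sum over $M$. ∎

## C. Proofs in Section 3.2

### C.1 Proof of Lemma 2

**Splitting a sample.** Let $\tau=\sigma^2+4\nu$, $\phi=\phi_\tau$, $c_+=\sigma^2$ and $c_-=\nu$. Fix a sign. Given a sample $x$, set $y_i=x+\xi_i$ for $i=1,\dots,4$. The $\xi_i$ are jointly Gaussian and independent of $x$, with covariance $4\nu I$ and pairwise cross-covariance $-c_\pm I$. Such vectors exist because $4\nu\ge3c_\pm$. Given the label $k$, each $y_i$ has covariance $P_k+\tau I$. The cross-covariance is $P_k$ for the sign $+$, and $-(I-P_k)$ for the sign $-$.

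We introduce a latent vector $\mu$ and a variance $v$:

- for the sign $+$, let $\mu\sim\mathcal N(0,P_k)$ and $v=\tau$;
- for the sign $-$, let $\mu=\mathrm i\mu'$ with $\mu'\sim\mathcal N(0,I-P_k)$, and $v=\tau+1=5\nu$.

Let $\varphi_v$ be the density of $\mathcal N(0,vI)$, extended analytically to $\mathbb C^n$. We claim that, given $k$, the joint density of the $y_i$ is
$$\mathbb E_\mu\prod_{i=1}^4\varphi_v(y_i-\mu).\tag{5}$$
For the sign $+$, this follows by comparing covariances. For the sign $-$, the product has modulus $e^{2\|\mu'\|^2/v}\prod_i\varphi_v(y_i)$, which is integrable because $v>4$. By Fubini's theorem, the Fourier transform of (5) at $(\theta_1,\dots,\theta_4)$ is
$$\exp\Big(\tfrac12q_{I-P_k}\big(\textstyle\sum_i\theta_i\big)-\tfrac v2\sum_i\|\theta_i\|^2\Big).$$
This is the characteristic function of $(y_1,\dots,y_4)$, which proves the claim.

Put $\omega(\mu)=\int\phi(y)\varphi_v(y-\mu)\,dy$. Since $\phi$ is even, $\omega$ is even, and it is real for both signs. By (5), given $k$,
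$$\mathbb E\omega^4=\mathbb E\prod_{i=1}^4\phi(y_i)\le p_k,\qquad \mathbb E(1-\omega)^2=\mathbb E\prod_{i=1}^2(1-\phi(y_i))\le1-p_k.\tag{6}$$

**The matrices.** Take two independent samples with labels $k,l$, and mark the variables of the second by a tilde. Define
$$a=\mu+\mathrm i\tilde\mu,\qquad X=aa^\top,\qquad\Omega=\omega(\mu)^2\omega(\tilde\mu)^2\ge0,$$
$$T_j^\pm=\rho^{-2j}\,\mathbb E\big[\Omega\,X^{\otimes j}(X^{\otimes j})^*\big].$$
Thus $T_j^\pm[H]=\rho^{-2j}\mathbb E[\Omega|f_H(a)|^2]$. Changing the sign of one latent vector conjugates $a$ and preserves $\Omega$, so $T_j^\pm$ is real. For both signs, given the labels,
$$\mathbb Eaa^\top=P_k-P_l,\qquad\mathbb Eaa^*\preceq2I,\qquad\mathbb E\Omega^2\le p_kp_l .$$

**Property (i).** Use the real part of the statistic
$$\rho^{-2j}\,\phi(y_1)\phi(y_2)\phi(\tilde y_1)\phi(\tilde y_2)\,f_H(y_3+\mathrm i\tilde y_3)\,f_{H'}(y_4-\mathrm i\tilde y_4).$$
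Adding a circular Gaussian to the argument of a polynomial does not change its mean. Hence
$$\iint f(y\pm\mathrm i\tilde y)\,\varphi_v(y-\mu)\varphi_v(\tilde y-\tilde\mu)\,dy\,d\tilde y=f(\mu\pm\mathrm i\tilde\mu)$$
for real $\mu,\tilde\mu$, and for complex ones by analyticity. Also, $\mu-\mathrm i\tilde\mu$ equals $\bar a$ or $-\bar a$, and $f_{H'}$ is even. By (5), the statistic has mean $H^\top T_j^\pm H'$.

By Hölder's inequality and Lemma 4(b), its second moment given the labels is at most
$$\sqrt{p_kp_l}\,\Big(\frac{C(\nu+r_k+r_l)}\rho\Big)^{4j}(2j)!^2 .$$
This is at most $L^{Ct}$ by (1) and (3).

**Property (ii).** Let $B=(P_k-P_l)/\rho$ and condition on the labels $(k,l)$, which have probability at least $w^2$. By (2), (6) and Markov's inequality, $\mathbb P(\Omega<1/16)\le8e^{-100L}$. Cauchy–Schwarz and hypercontractivity give
$$\mathbb E\big[|f_H(a)|^2\mathbf 1\{\Omega<1/16\}\big]\le3\cdot9^te^{-50L}\,\mathbb E|f_H(a)|^2\le\tfrac12\mathbb E|f_H(a)|^2 .$$
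Therefore, by Lemma 4(b),
$$T_j^\pm[H]\ge\frac{w^2}{32}\rho^{-2j}|\mathbb Ef_H(a)|^2=\frac{w^2}{32}\cdot\frac{\langle f_H,q_B^j\rangle_{\mathcal F}^2}{(2^jj!)^2}.$$

**A truncation principle.** In the rest of the proof, we bound expectations of the following kind. The integrand is one or two independent weights $\Omega$ times a factor bounded by $O(t)$ powers of the norms of the corresponding vectors $a$. Given the labels, this factor has $L^4$ norm at most $(C(n+t))^{Ct}\le e^{CL^2}$.

Labels with $r_k>L\rho$ have $p_k\le e^{-L^3}$ by (2). Hölder's inequality and $\mathbb E\Omega^2\le p_kp_l$ show that they contribute at most $e^{-cL^3}$. The same bound holds for the contribution of any event whose probability given the labels is $O(e^{-L^3})$. Up to this error, we may assume that all labels have $r_k\le L\rho$, and that (4) holds with $s=L^3$ for any bounded number of quadratic forms.

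**Property (iii).** We have
$$T_j^\pm[H\otimes B]=\rho^{-2(j-1)}\,\mathbb E\big[\Omega\,|f_H(a)|^2\,|q_B(a)/\rho|^2\big].$$
Given labels $k,l$ with $r_k,r_l\le L\rho$, the mean of $q_B(a)$ is $\langle B,P_k-P_l\rangle$, of modulus at most $24L\rho$. By (4), its real and imaginary parts deviate by at most $CL^3$. Thus $|q_B(a)/\rho|\le CL^3$ outside the negligible events, which proves (iii).

**Property (iv).** At $j=0$, we have $T_0^\pm=\mathbb E\Omega\le1$. Now take independent variables $(a_+,\Omega_+)$ and $(a_-,\Omega_-)$ for the two signs. Then
$$\Phi(V)=\rho^{-4j}\,\mathbb E\Big[\Omega_+\Omega_-\big|(X_+^{\otimes j})^*\Pi_VX_-^{\otimes j}\big|^2\Big].$$
Replacing $V$ by $V\otimes\mathcal E$ multiplies the integrand by $|a_+^*a_-|^4/\rho^4$.

Up to unit factors, $a_+^*a_-$ is a sum of four inner products between independent vectors with laws $\mathcal N(0,P_k)$ and $\mathcal N(0,I-P_l)$, for various labels $k,l$. Each is a centered bilinear form in standard Gaussians. Its matrix has squared Frobenius norm $\operatorname{tr}(P_k(I-P_l))$. We have the identity
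$$\operatorname{tr}(P_k(I-P_l))+\operatorname{tr}(P_l(I-P_k))=\|P_k-P_l\|_F^2+\operatorname{tr}(P_k-P_k^2)+\operatorname{tr}(P_l-P_l^2).\tag{7}$$
Both terms on the left are nonnegative, and the last two terms on the right vanish. So the Frobenius norm is at most $2L\rho$ when $r_k,r_l\le L\rho$. By (4), $|a_+^*a_-|\le CL^4\rho$ outside the negligible events. This proves (iv). ∎

### C.2 Proof of Proposition 1

We store an orthonormal basis of $V_j$ by its coordinates in the product basis of $V_{j-1}\otimes\mathcal E$. The polynomials of the basis tensors can then be evaluated recursively.

Given $V_{j-1}$, let $F=V_{j-1}\otimes\mathcal E$, and let $A^\pm$ be the compressions of $T_j^\pm$ to $F$. By Lemma 2(i), we can compute symmetric estimates with $\|\hat A^\pm-A^\pm\|\le\xi$, where $\xi\le\varepsilon/2$ and $6\xi\dim F\cdot\|T_j^\pm\|\le1$. We truncate twice.

1. Let $V'$ be spanned by the eigenvectors of $\hat A^+$ with eigenvalue at least $\varepsilon$. Let $W_j^+$ be its orthogonal complement in $F$.
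2. Let $V_j$ be spanned by the eigenvectors with eigenvalue at least $\varepsilon$ of the compression of $\hat A^-$ to $V'$. Let $W_j^-$ be its orthogonal complement in $V'$.

The bounds on $W_j^\pm$ are immediate. Since $\Pi_{V'}$ commutes with $\hat A^+\succeq-\xi I$, we have $\Pi_{V'}\hat A^+\Pi_{V'}\preceq\hat A^++\xi I$. Hence $\Pi_{V'}A^+\Pi_{V'}\preceq A^++3\xi I$. Taking the trace against $A^-\succeq0$ gives $\Phi(V')\le\Phi(F)+1/2$. The same argument inside $V'$, with the signs exchanged, gives $\Phi(V_j)\le\Phi(V')+1/2$.

By Lemma 2(iv), $\Phi(V_j)\le L^C\Phi(V_{j-1})+2$, and so $\Phi(V_j)\le L^{Ct}$. Both compressions of $T_j^\pm$ to $V_j$ are at least $(\varepsilon/2)I$. Therefore $\varepsilon^2\dim V_j/4\le\Phi(V_j)$. The exponents in the resulting dimension and cost bounds do not depend on $\varepsilon$. ∎

### C.3 Proof of Proposition 2

Apply Proposition 1 with $\varepsilon=\gamma^2$ and $\gamma=Z^{-C_2}$, where the absolute constant $C_2$ is fixed below. Since $L$ is large, $e^{-cL^3}\le\varepsilon$. Define
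$$Q_0^\pm=0,\qquad Q_j^\pm=Q_{j-1}^\pm\otimes I+\Pi_{W_j^\pm}.$$
Then $\Pi_{V_j}$, $Q_j^+$ and $Q_j^-$ are mutually orthogonal projectors that sum to the identity on $\mathcal E^{\otimes j}$. Put
$$R_j[H]=\gamma\|H\|^2+\gamma^{-1}\big(T_j^+[Q_j^+H]+T_j^-[Q_j^-H]\big).$$

This form has two properties for every target $B$. First,
$$Q_j^\pm(H\otimes B)=(Q_{j-1}^\pm H)\otimes B+\Pi_{W_j^\pm}(H\otimes B).$$
Apply Lemma 2(iii) to the first term and Proposition 1 to the second. Since $\varepsilon/\gamma=\gamma$, this gives
$$R_j[H\otimes B]\le L^CR_{j-1}[H].\tag{8}$$
Second, if $\Pi_{V_j}H=0$, then $H=Q_j^+H+Q_j^-H$. Applying Lemma 2(ii) to each term, with the matching sign, gives
$$|\langle f_H,q_B^j\rangle_{\mathcal F}|\le Z^C\sqrt{\gamma R_j[H]}.\tag{9}$$
The constants in (8) and (9) do not depend on $C_2$.

**Construction.** Let $\mathcal U_0=\mathbb R$. On $\mathcal U_{j-1}\otimes\mathcal E$, estimate the quadratic form $\|f_H\|_{\mathcal F}^2+R_j[H]$ to operator norm error $\gamma/2$. The estimate has the form
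$$\|H\|_*^2=\|f_H\|_{\mathcal F}^2+\tilde R_j[H],\qquad\tfrac12R_j\preceq\tilde R_j\preceq\tfrac32R_j .$$
Let $\mathcal N_j$ be the kernel of $\Pi_{V_j}$ in $\mathcal U_{j-1}\otimes\mathcal E$. Let $\mathcal U_j$ be its $*$-orthogonal complement in that space. Then $\dim\mathcal U_j\le\dim V_j$. We output $\mathcal U=\mathcal U_t$ with the last inner product.

**Approximation.** Fix a target $B$, and put $e_j(H)^2=\|f_H-q_B^j\|_{\mathcal F}^2+R_j[H]$. Start from $H_0=1$, for which $e_0(H_0)=\sqrt\gamma$. Given $H_{j-1}\in\mathcal U_{j-1}$, let $G=H_{j-1}\otimes B$. Lemma 4(a) and (8) give $e_j(G)\le L^Ce_{j-1}(H_{j-1})$.

Let $H'$ be the $*$-orthogonal projection of $G$ onto $\mathcal N_j$, and set $H_j=G-H'\in\mathcal U_j$. By Cauchy–Schwarz and (9),
$$\begin{aligned}\|H'\|_*^2=\langle G,H'\rangle_*&=\langle f_G-q_B^j,f_{H'}\rangle_{\mathcal F}+G^\top\tilde R_jH'+\langle q_B^j,f_{H'}\rangle_{\mathcal F}\\&\le\big(3e_j(G)+Z^C\sqrt\gamma\big)\|H'\|_* .\end{aligned}$$
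Therefore
$$e_j(H_j)\le e_j(G)+\sqrt2\,\|H'\|_*\le L^Ce_{j-1}(H_{j-1})+Z^C\sqrt\gamma .$$
It follows that $e_t(H_t)\le Z^C\sqrt\gamma$, with $C$ independent of $C_2$. A large $C_2$ gives the claimed accuracy.

**Cost.** Store the $\mathcal U_j$ in the same way as the $V_j$. The matrix of tensor inner products between the bases of $\mathcal U_j$ and $V_j$ is computed from the one at level $j-1$. These matrices determine the kernels $\mathcal N_j$.

To estimate $R_j$ by Lemma 2(i), we must evaluate $f_{Q_j^\pm H}(x)$ for $H\in\mathcal U_{j-1}\otimes\mathcal E$. This is a sum over $i\le j$. For the $i$-th term, contract the last $j-i$ factors of $H$ with $xx^\top$, which gives an element of the complexification of $\mathcal U_{i-1}\otimes\mathcal E$. Pair it with $\Pi_{W_i^\pm}(xx^\top)^{\otimes i}$, using the stored inner products.

The Fischer Gram matrix is estimated by sampling $u$. The second moments are at most $L^{Ct}$ by hypercontractivity. All matrices involved have size at most $Z^C$. ∎

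### C.4 Proof of Lemma 3

Write $\phi=\phi_{\sigma^2}$. Given the label $k$, the vector $\zeta=x+\mathrm iy$ satisfies $\mathbb E\zeta\zeta^\top=P_k-M$. By Cauchy–Schwarz, Lemma 4(b), (3) and $\nu\le\rho/\sqrt t$,
$$\rho^{-2t}\,\mathbb E[\phi(x)|f(\zeta)|^2]\le\sqrt{p_k}\Big(\frac{C(\nu+r_k/\sqrt t)}\rho\Big)^{2t}\|f\|_{\mathcal F}^2\le\Gamma^2\|f\|_{\mathcal F}^2 .$$
This proves both upper bounds.

For the lower bound, let $D=\rho B=P_k-P_l$, $\Sigma=M+\sigma^2I$ and $Y_j=\mathbb E_y\,q_D(x+\mathrm iy)^j$. Then $m(q_B^t)=\rho^{-2t}\mathbb E[\phi(x)Y_t]$. We bound $Y_t$ from below for each fixed $x$.

For small $\lambda$, a Gaussian integral gives
$$\log\sum_{j\ge0}\frac{Y_j\lambda^j}{j!}=\lambda\,x^\top D(I+2\lambda\Sigma D)^{-1}x-\tfrac12\log\det(I+2\lambda\Sigma D)=\sum_{i\ge1}h_i\lambda^i,$$
where
$$h_i=(-2)^{i-1}\Big(x^\top D(\Sigma D)^{i-1}x-\tfrac1i\operatorname{tr}(\Sigma D)^i\Big).$$
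Put $b^2=\|Dx\|^2/\nu+\|D\|_F^2+t$ and $\beta=20\nu\sqrt t\,b$. Since $\|\Sigma\|\le\nu$ and $\|D\|\le1$, we have $|h_i|\le(2\nu)^ib^2$ for $i\ge2$. Since $4\nu t/\beta\le1/5$,
$$\sum_{i\ge2}i|h_i|\Big(\frac{2t}\beta\Big)^{i-1}\le2\nu b^2\sum_{i\ge2}i\Big(\frac{4\nu t}\beta\Big)^{i-1}\le\frac{24\nu^2tb^2}\beta\le\frac\beta2.\tag{10}$$
Differentiating the generating function gives $Y_0=1$ and
$$Y_{j+1}=h_1Y_j+\sum_{i=2}^{j+1}ih_i\frac{j!}{(j+1-i)!}Y_{j+1-i}.$$
For $j<t$, the ratio of factorials is at most $t^{i-1}$. There are two cases.

- If $|h_1|\ge\beta$, induction shows that $Y_{j+1}/(h_1Y_j)\in[1/2,3/2]$. Indeed, the earlier steps give $|Y_{j+1-i}|\le(2/\beta)^{i-1}|Y_j|$, and (10) applies. As $t$ is even, $Y_t\ge(h_1/2)^t$.
- If $|h_1|<\beta$, induction and (10) give $|Y_j|\le(2\beta)^j$.

In both cases, $Y_t\ge(h_1/2)^t-2(2\beta)^t$. Under every label, $\mathbb E\|Dx\|^t\le(C\sqrt\nu(\|D\|_F+\sqrt t))^t$. Since $\|D\|_F\le12\rho$ and $\sqrt t\le\rho$, we get $\mathbb E\beta^t\le(C\nu\sqrt t\,\rho)^t$.

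The variable $h_1=\langle D,xx^\top-\Sigma\rangle$ has means under the labels $k$ and $l$ that differ by $\|D\|_F^2\ge\rho^2/64$. Under one of these labels, its mean has modulus at least $\rho^2/128$, while its standard deviation is at most $C\nu\rho$. By (1), (2) and Chebyshev's inequality, with probability at least $1/2$ under that label, $\phi(x)=1$ and $|h_1|\ge\rho^2/256$. Since $\phi\,h_1^t\ge0$ under all labels,
$$m(q_B^t)\ge\frac w2\,512^{-t}-\Big(\frac{C\nu\sqrt t}\rho\Big)^t\ge wc^t,$$
where the last step uses (1). ∎

### C.5 Proof of Proposition 3

**The polynomial.** Estimate the functional $H\mapsto m(f_H)$ on $\mathcal U$ by a real linear functional $\hat m$ with error at most $\Gamma\sqrt\gamma\,\|H\|/2$. By Lemma 3, $|\hat m(H)|\le2\Gamma\|H\|_*$. Let $G\in\mathcal U$ represent $\hat m$ in the inner product $\langle\cdot,\cdot\rangle_*$, and put $g=f_G$. Then $\|g\|_{\mathcal F}\le\|G\|_*\le2\Gamma$.

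Let $B$ be a target with $\|B\|_F\ge1/8$, and take $H$ from Proposition 2. The number $\hat m(H)=\langle H,G\rangle_*$ is within $2\Gamma Z^{-5}$ of both $\langle q_B^t,g\rangle_{\mathcal F}$ and $m(q_B^t)$. Since $\Gamma\le C^t$ and $L$ is large, Lemma 3 gives
$$\langle q_B^t,g\rangle_{\mathcal F}\ge wc^t/2.\tag{11}$$

**The statistic.** Put
$$\zeta=x^\circ+\mathrm ix,\qquad\Psi(\zeta)=\mathbb E_u|g(\zeta+\sqrt\nu\,u)|^2 .$$
Note that $\mathbb E\zeta\zeta^\top=P_k-P_l$.

If $k=l$, Lemma 4(b) with $D=0$ gives $\mathbb E\Psi(\zeta)\le\theta:=(C\nu/\sqrt t)^{2t}$. So $\Psi(\zeta)\le e^{20L}\theta$ with probability at least $1-e^{-20L}$.

Suppose instead that $\|P_k-P_l\|_F\ge\rho/8$. By Lemma 4(b) and (11),
$$\mathbb Eg(\zeta)=\frac{\rho^t\langle g,q_B^t\rangle_{\mathcal F}}{2^tt!}\ge w\Big(\frac{c\rho}t\Big)^t .$$
By the Paley–Zygmund inequality and hypercontractivity, $|g(\zeta)|^2\ge|\mathbb Eg(\zeta)|^2/2$ with probability at least $81^{-t}/4\ge e^{-5L}$. The vector $\zeta$ is the image of a real standard Gaussian under a linear map of norm at most $\sqrt\nu$. By concentration, with probability at least $1-e^{-20L}$ there is $h\in\mathbb C^n$ such that
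$$\|h\|^2\le C\nu L,\qquad|g(\zeta+h)|^2\ge|\mathbb Eg(\zeta)|^2/2 .$$
For polynomials we have the reproducing identity
$$g(\zeta+h)=\mathbb E_u\big[g(\zeta+\sqrt\nu\,u)\,e^{u^*h/\sqrt\nu}\big],$$
which can be checked on monomials in $u$. Cauchy–Schwarz then gives $|g(\zeta+h)|^2\le\Psi(\zeta)e^{\|h\|^2/\nu}$. On the above event, therefore,
$$\Psi(\zeta)\ge e^{-CL}(c\rho/t)^{2t}>4e^{20L}\theta,$$
where the last inequality is (1).

**The test.** Estimate $\Psi(\zeta)$ by averaging over $e^{CL}$ draws of $u$. By hypercontractivity and Chebyshev's inequality, the estimate is correct within a factor of two with probability at least $1-e^{-20L}$. Accept if and only if it is at most $2e^{20L}\theta$. ∎

## D. Proofs in Section 3.3

*Proof of Proposition 4.* All labels occur among the seeds except with probability $Ke^{-3L}\le e^{-2L}$. It remains to show that a seed with label $k$ produces a matrix within $\rho/2$ of $P_k$.

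**Which samples are kept.** Let $x$ be a new sample with label $l$. Call it a mistake to discard $x$ when $l=k$, or to keep it when $\|P_l-P_k\|_F\ge\rho/8$. By Lemma 1, except with probability $2e^{-100L}$, both $M=J(x^\circ)$ and $J(x)$ are within $2\rho$ of their respective projectors.

On this event, $k$ is near for $M$. The condition $\|J(x)-M\|_F\le4\rho$ holds if $l=k$, and whenever it holds, $l$ is near for $M$. A mistake then requires an error of the test of some member of $\mathcal L$ for which both $k$ and $l$ are near. By Proposition 3 and a union bound over $\mathcal L$, the mistake probability is at most $e^{-15L}$.

By Markov's inequality, except with probability $Ke^{-10L}\le e^{-9L}$ over the seed, the mistake probability given the seed is at most $e^{-5L}$ for every $l$. Fix such a seed. A new sample is kept with probability at least $w/2$.

**The average.** Write
$$\mathbb E[xx^\top-\sigma^2I\mid\text{kept}]=\bar P+\bar\Xi,$$
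where $\bar P=\mathbb E[P_l\mid\text{kept}]$ and $\bar\Xi=\mathbb E[xx^\top-\sigma^2I-P_l\mid\text{kept}]$. Then
$$\|\bar P-P_k\|_F\le\rho/8+2\sqrt n\,e^{-5L}/w\le\rho/7 .$$
Integrating the tail bound (4) on an event of probability at least $e^{-L}/2$ shows that, for every symmetric $D$,
$$\langle\bar\Xi,D\rangle\le C\nu\big(\sqrt L\,\|D\|_F+L\|D\|\big).$$
Since $\mathbb E\|x\|^4\le3\nu^2n^2$, Chebyshev's inequality shows that the empirical average $S$ is within Frobenius distance $\nu$ of $\bar P+\bar\Xi$, except with probability $e^{-9L}$.

**The projection.** Let $M'$ be the Frobenius projection of $S$ onto the convex set $\mathcal K$, and put $D=M'-P_k$. Then $\|D\|\le1$, and
$$\|D\|_F^2\le\langle S-P_k,D\rangle\le\big(\rho/7+C\nu\sqrt L\big)\|D\|_F+C\nu L .$$
By (1), this forces $\|D\|_F\le\rho/2$. A union bound over the at most $e^{2L}$ seeds and the $O(t|\mathcal L|)$ matrix estimates completes the proof. ∎

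## E. Proofs in Section 2.4

*Proof of Theorem 1.* Since $\rho_*\ge1$, there are at most $L$ rounds, each of cost $Z^C$. By Proposition 4, all succeed except with probability $2Le^{-2L}\le\delta$. The final list is a $\rho$-cover with $\rho\le\Delta/10$.

Members close to the same $P_k$ are within $2\rho$ of each other, and members close to different projectors are at least $8\rho$ apart. Step 3 therefore keeps exactly one member for each $k$. Passing to the nearest projector at most doubles the distance to $P_k$. This proves (i).

The output is a $(\Delta/5)$-cover, and $\|\hat P_l-P_k\|_F\ge4\Delta/5$ for $l\ne k$. Lemma 1 bounds the error probability by $2K\exp(-c\Delta^2/\nu^2)$. The factor $2K$ is absorbed because $\Delta^2/\nu^2\ge C_0L$. This proves (ii).

For (iii), estimates of the same projector from the two halves are within $2\Delta/5$. Estimates of different projectors are at least $3\Delta/5$ apart. Matching nearest estimates therefore aligns the two sets of labels. Each half is independent of the projectors used to label it, so (ii) and a union bound apply. ∎

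*Proof of Corollary 1.* Take $\Lambda=C_0L^\eta$, so that $\log L/\log\Lambda\le1/\eta$. For large $C$, we have $N\ge2N_0$ and $N\exp(-c\Delta^2/\nu^2)\le1/N\le\delta$. ∎

*Proof of Theorem 2.* Let $k,l$ attain $\Delta$. Write $\Sigma_k=P_k+\sigma^2I$, so that $\Sigma_k^{-1}=\sigma^{-2}I-P_k/(\sigma^2\nu)$. The two Kullback–Leibler divergences between these components sum to
$$\tfrac12\operatorname{tr}\big[(\Sigma_k-\Sigma_l)(\Sigma_l^{-1}-\Sigma_k^{-1})\big]=\frac{\Delta^2}{2\sigma^2\nu}.$$
The Bretagnolle–Huber inequality states that $\int\min(p,q)\ge\frac12e^{-\mathrm{KL}(p\|q)}$ (Tsybakov, 2009). So the Bayes error for one label is at least $\epsilon=\frac w2e^{-\Delta^2/(2\sigma^2\nu)}$.

Given the data and the parameters, the labels are independent. The largest posterior probability of a labeling thus has expectation at most $(1-\epsilon)^N$. A partition corresponds to at most $K!$ labelings, which proves the bound. Under the two stated conditions, it is at most $\exp(N^{1/4}-N^{3/8}/2)$. ∎

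*Proof of Corollary 2.* For (a), multiply each sample by an independent $s>0$ with $ds^2\sim\chi_d^2$. This makes $sa$ standard Gaussian. If $s\le2$, add independent noise $\mathcal N(0,(4-s^2)\sigma^2I)$. The result can be coupled with a sample from Definition 1 at noise level $2\sigma$, except with probability $\mathbb P(s>2)\le e^{-cd}$. Since $\Delta^2\le2d$, the total coupling error is absorbed in the last term of Theorem 1(iii).

For (b), omit the rounding to projectors in Step 3. The only other use of $P_k^2=P_k$ is in (7). Its last two terms now sum to at most $2\Lambda\nu^2L^2\le200L\rho^2$, so Lemma 2(iv) holds with a different constant. ∎
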